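\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A_{\mathrm{fin}}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Co}{\mathrm{Co}_0}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{On the classification of automorphic products of singular weight}
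\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A singular product is a modular form of weight $l/2-1$ on $\mathrm{O}(l,2)$ whose zeros are rational quadratic divisors. Borcherds asked for a classification of these forms. We solve this problem up to commensurability for all even $l$, with no assumption on the lattice, the group or the character. Exactly $27$ similarity classes of rational quadratic spaces carry a singular product, and they are the spaces attached to the elements of Conway's group. We also prove that (1) every nonzero cuspidal boundary value of such a product is one of the multiplicative eta products of Dummit, Kisilevsky and McKay; (2) a prime is bad for some such product if and only if it divides the order of the Mathieu group $M_{24}$.
\end{abstract}

\maketitle

\section{Introduction}
In 1995 Borcherds \cite{Bor95} showed that the denominator of the fake monster Lie algebra is a modular form $\Phi_{12}$ on $\Orth(26,2)$. It has an infinite product expansion, and its weight is the smallest that a non-constant form on this group can have. Forms with these two properties are hyperbolic analogues of the Macdonald identities. Borcherds asked whether their number is finite and proposed to classify them (\cite[\S 17, Problem 3]{Bor95}, \cite[Problem 16.2]{Bor98}).

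Let $V$ be a rational quadratic space of signature $(l,2)$ with $l\geq 3$, and write $Q(v)=(v,v)/2$. Fix a component $\mathcal A$ of
$$
\{\cZ\in V\otimes\CC : (\cZ,\cZ)=0,\ (\cZ,\bar\cZ)<0\}
$$
and let $\Orth^+(V)$ be its stabilizer. A \emph{modular form} of weight $k\in\ZZ$ on $V$ is a holomorphic function on $\mathcal A$ which is homogeneous of degree $-k$ and transforms by a character under some arithmetic subgroup of $\Orth^+(V)$. A \emph{singular product} is a nonzero modular form $F$ of weight $l/2-1$ whose zero set is a union of divisors $r^\perp$ with $r\in V$ and $Q(r)>0$. We call these divisors the \emph{mirrors} of $F$. Every holomorphic Borcherds product of singular weight is a singular product.

The main source of examples is Conway's group $\Co$, the automorphism group of the Leech lattice $\Lambda$. Borcherds \cite{Bor92} attached to each $g\in\Co$ a twisted denominator $\Phi_g$. Completing work of Scheithauer, Wang and Williams \cite{WW22} proved that if the fixed lattice $\Lambda^g$ is nonzero, then $\Phi_g$ is a singular product on $(2U\oplus\Lambda^g)\otimes\QQ$, where $U$ is a hyperbolic plane.

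In the opposite direction, Wang and Williams \cite{WW23} proved that singular products are reflective. With Wang's classification of reflective modular forms of large rank \cite{Wan23}, this gives $l\leq 20$ or $l=26$. Li and Wang \cite{LW26} recently proved that there are finitely many singular products up to conjugation, using a convergence theorem for lattices of higher rank. Explicit classifications have required hypotheses on the lattice. They cover lattices of prime or squarefree level under further assumptions \cite{Sch06,Sch17,Dit19,WW22}, maximal lattices \cite{WW22}, and lattices of type $2U\oplus L$ \cite{DSW23,SWW26}. One cannot reduce to these cases by symmetrization, because symmetrization raises the weight.

In this paper we remove all such hypotheses and determine the spaces, and hence the commensurability classes of groups, which carry a singular product. \emph{We assume throughout that $l=2k+2$ is even}, so that the singular weight $k$ is a positive integer.

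A space with a singular product has the form $V=2U\oplus K$, with $K$ positive definite of dimension $2k$. Let $D$ be the discriminant of the field $\QQ\bigl(\sqrt{(-1)^k\det K}\bigr)$. Let $\Sigma$ be the set of primes $p$ for which $K\otimes\QQ_p$ has an anisotropic kernel of dimension $4$. The triple $(l,D,\Sigma)$ determines $V$ up to similarity.

\begin{theorem}\label{MTH1}
Let $V$ be a rational quadratic space of signature $(l,2)$ with $l\geq 4$ even. The following are equivalent.
\begin{enumerate}
\item There is a singular product on $V$.
\item $V$ is similar to $(2U\oplus\Lambda^g)\otimes\QQ$ for some $g\in\Co$.
\item $V$ is similar to one of the $27$ spaces in Table \ref{tab}.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\caption{The $27$ spaces, each with the cycle shape of one corresponding $g\in\Co$. A blank entry means that $\Sigma$ is empty.}\label{tab}
\renewcommand\arraystretch{1.3}
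\footnotesize
\[
\begin{array}{|c|c|c||c|c|c|c||c|c|c|c|}
\hline
l&D&g&l&D&\Sigma&g&l&D&\Sigma&g\\ \hline
4&-3&3^{-1}9^3&6&1&2&6^4&8&-4&&4^6\\
4&-4&12^2&6&1&3&1^33^{-2}9^3&8&-7&&1^37^3\\
4&-7&3^121^1&6&1&5&1^13^15^115^1&8&-8&&1^22^14^18^2\\
4&-8&2^24^{-1}8^{-1}16^2&6&1&7&1^12^17^114^1&10&1&&3^8\\
4&-11&2^122^1&6&1&11&1^211^2&12&-4&&1^42^24^4\\
4&-15&1^23^{-1}5^{-1}15^2&6&5&&1^{-1}5^5&14&1&2&2^{12}\\
4&-20&4^120^1&6&8&&1^{-2}2^34^18^2&14&1&3&1^63^6\\
4&-23&1^123^1&6&12&&1^12^23^14^{-2}12^2&18&1&&1^82^8\\
4&-24&1^13^{-1}4^16^18^{-1}24^1&8&-3&&1^{-3}3^9&26&1&&1^{24}\\ \hline
\end{array}
\]
\end{table}

For $l=4$ the set $\Sigma$ is always empty, and the theorem says that Hermitian modular forms of degree two and weight one with such a divisor exist over exactly nine imaginary quadratic fields. (Sun, Wang and Williams \cite{SWW26} found $27$ products on lattices $2U\oplus L$. The equality of the two numbers is accidental.)

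The proof studies the values of $F$ on the one-dimensional cusps, which are elliptic modular forms of weight $k$. For $\Phi_{12}$ the only nonzero value is $\eta^{24}$. For positive integers $m$ and $h$ we put
$$
\Gamma(m,h)=\left\{\sm abcd\in\SL_2(\ZZ): a\equiv d\equiv 1,\ c\equiv 0 \bmod mh,\quad b\equiv 0\bmod h\right\}.
$$

\begin{theorem}\label{MTH2}
Let $f$ be a nonzero boundary value of a singular product of weight $k\in\ZZ$. Up to a constant factor and the action of $\GL_2^+(\QQ)$, one of the following holds.
\begin{enumerate}
\item $f$ is a cusp form $\prod_d\eta(d\tau)^{b_d}$, where $\prod_d d^{b_d}$ is one of the $28$ shapes
\begin{gather*}
1^{24},\ 2^{12},\ 3^8,\ 4^6,\ 6^4,\ 12^2,\quad 1^82^8,\ 2^44^4,\ 4^28^2,\ 8^116^1,\quad 1^63^6,\ 2^36^3,\ 3^29^2,\ 6^118^1,\\
1^42^24^4,\quad 1^45^4,\ 2^210^2,\ 4^120^1,\quad 1^22^23^26^2,\ 2^14^16^112^1,\quad 1^37^3,\ 3^121^1,\\
1^22^14^18^2,\quad 1^211^2,\ 2^122^1,\quad 1^12^17^114^1,\quad 1^13^15^115^1,\quad 1^123^1.
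\end{gather*}
\item $f$ is not a cusp form, $k\leq 4$, and $f$ is a modular form for some $\Gamma(m,h)$ whose zeros are simple and lie at cusps. The integer $mh$ is at most $36$, is divisible by $D$, and has no prime factor larger than $11$.
\end{enumerate}
\end{theorem}

The forms in (1) are exactly the multiplicative eta products of integral weight \cite{DKM85,Koi84}. All but $3^29^2$, $6^118^1$ and $8^116^1$ are cycle shapes in $\Co$, and so occur as boundary values of the forms $\Phi_g$.

We call a prime $p$ \emph{good} for $F$ if $F$ has level one at $p$. This means that the closure of the stabilizer of $F$ in $\Spin(V)(\Af)$ contains $\Spin(M_p)$, for some lattice $M_p\subset V\otimes\QQ_p$ which is even and unimodular after scaling. Otherwise $p$ is \emph{bad}.

\begin{theorem}\label{MTH3}
A prime is bad for some singular product of integral weight if and only if it is $2$, $3$, $5$, $7$, $11$ or $23$.
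\end{theorem}

These results do not finish Borcherds' problem. We do not list the individual products on each of the $27$ spaces, we do not decide whether the three exceptional shapes occur, and we do not treat odd $l$.

Our starting point is the case of an empty root system in \cite[Theorem 2.1]{Wan23}, where the lattice splits $2U$ and the boundary value is a power of $\eta$. The idea of classifying singular products at a cusp where they do not vanish is due to Wang and Williams \cite{WW22}, and the valence formula was used to bound levels in \cite{Sch17,DSW23}. Those arguments work with the input of the Borcherds lift, which is hard to control at arbitrary level. We work with the mirrors instead. Wherever $f$ vanishes, $F$ has a family of parallel mirrors, and the reflections in them force $f$ to be a power series in its own leading term. This property determines the level of $f$. The angles between mirrors at two different cusps then control $K$.

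In Section \ref{sec:mirrors} we describe the mirrors near a one-dimensional cusp. Theorems \ref{MTH2}, \ref{MTH1} and \ref{MTH3} are proved in Sections \ref{sec:boundary}, \ref{sec:spaces} and \ref{sec:primes}, respectively.

\section{Mirrors near a one-dimensional cusp}\label{sec:mirrors}
\subsection{Known results}
Let $F$ be a singular product of weight $k$ on $V$. We use three facts.
\begin{enumerate}
\item[(A)] Every Fourier expansion of $F$ is supported on isotropic vectors (see \cite[\S 2]{WW23}).
\item[(B)] For every mirror $r^\perp$ the reflection $\sigma_r$ satisfies $F\circ\sigma_r=-F$, and all these reflections preserve a common lattice $M\subset V$ \cite[Theorems 1.2 and 1.4]{WW23}.
\item[(C)] $F$ is invariant under a congruence subgroup of $\Spin(V)(\QQ)$.
\end{enumerate}
To obtain (C), note that $V$ has Witt index two by (A). Arithmetic subgroups of $\Spin(V)$ therefore have finite abelianization, and the congruence kernel is central \cite{Rag76}. It is trivial by \cite{PR96}, because the real group $\Spin(l,2)$ is not topologically simply connected.

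By (B), the primitive vectors of $M$ which define mirrors have bounded norm. Taking the trace of $\sigma_r\sigma_{r'}$, we also find that any two mirrors satisfy
\begin{equation}\label{eq:cartan}
\frac{(r,r')^2}{Q(r)Q(r')}\in\ZZ.
\end{equation}

\subsection{The Fourier--Jacobi expansion}
We write vectors of $V=2U\oplus K$ as $v=(x_1,x_2,\lambda,y_2,y_1)$ with $Q(v)=Q(\lambda)-x_1y_1-x_2y_2$. The first two coordinate vectors $e_1,e_2$ span an isotropic plane. We regard $F$ as a function of $Z=(\tau,z,\omega)$ through
$$
\cZ=(Q(z)-\tau\omega,\ \omega,\ z,\ \tau,\ 1),\qquad \tau,\omega\in\HH,\quad z\in K\otimes\CC,\quad \im\tau\im\omega>Q(\im z).
$$
Put $\ee(x)=e^{2\pi ix}$, $q=\ee(\tau)$, $\zeta^\lambda=\ee((\lambda,z))$ and $s=\ee(\omega)$. Then
$$
F=f(\tau)+\sum_{t>0}\phi_t(\tau,z)s^t,
$$
and $f$ is the \emph{boundary value} at the plane $\langle e_1,e_2\rangle$. By (A) some boundary value is nonzero, and we assume from now on that $f\neq0$.

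Some $\phi_t$ is nonzero, since the support of the Fourier expansion is invariant under an arithmetic subgroup of $\Orth(U\oplus K)$. We rescale $\omega$ and the form on $K$ so that the least such $t$ is $1$. This replaces $V$ by a similar space. By (A),
$$
\phi:=\phi_1=\sum_{\lambda\in K}a(\lambda)q^{Q(\lambda)}\zeta^\lambda .
$$

We may replace $F$ by $F\circ\gamma$ for any $\gamma\in\Orth^+(V)$. Two kinds of substitutions will be used. The \emph{Heisenberg substitutions}
$$
(\tau,z,\omega)\mapsto(\tau,\ z+\mu\tau+\mu',\ \omega+(\mu,z)+Q(\mu)\tau+x),\qquad \mu,\mu'\in K,\ x\in\QQ,
$$
do not change $f$. They translate the function $a$ by $\mu$ and multiply it by a character and a constant. Since $F$ is invariant under a lattice of them, $a$ is periodic and is supported on a lattice.

A matrix $\gamma\in\GL_2^+(\QQ)$ acts on $(y_2,y_1)$ in the standard way, on $(x_2,x_1)$ by its inverse transpose, and trivially on $K$. For $\gamma\in\SL_2(\QQ)$ we have
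$$
F\circ\gamma=f|\gamma+\sum_{t\geq1}(\phi_t|\gamma)s^t,
$$
with the usual slash operators of weight $k$ on modular forms and Jacobi forms. For general $\gamma$ we rescale again as above. By (C), $f$ is a modular form for a congruence subgroup.

\subsection{The mirrors}
The majorant at $Z$ is the positive definite form
$$
\|v\|_Z^2=(v,v)+\frac{|(v,\cZ)|^2}{\im\tau\im\omega-Q(\im z)}.
$$

\begin{lemma}\label{lem:perp}
Let $Z_y$ be a sequence of points lying on mirrors $r_y^\perp$. If $e\in V$ satisfies $\|e\|_{Z_y}\to0$, then $(r_y,e)=0$ for all large $y$.
\end{lemma}
\begin{proof}
Choose $r_y$ primitive in $M$. Then $\|r_y\|_{Z_y}^2=(r_y,r_y)$ is bounded, so $|(r_y,e)|\leq\|r_y\|_{Z_y}\|e\|_{Z_y}$ tends to zero. But $(M,e)$ is discrete.
\end{proof}

\begin{lemma}\label{lem:unit}
The form $f$ has no zeros in $\HH$.
\end{lemma}
\begin{proof}
Suppose that $f(\tau_0)=0$. Since $F(\tau,0,iy)\to f(\tau)$ as $y\to\infty$, Hurwitz's theorem gives zeros $(\tau_y,0,iy)$ of $F$ with $\tau_y\to\tau_0$. By Lemma \ref{lem:perp} there is a mirror $r^\perp$ with $r$ orthogonal to $e_1$ and $e_2$. The reflection $\sigma_r$ fixes $\tau$, and changes $z$ and $\omega$ by affine functions of $(\tau,z)$. Letting $\im\omega\to\infty$ in $F\circ\sigma_r=-F$ yields $f=-f$, a contradiction.
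\end{proof}

The next lemma is the key to the paper.

\begin{lemma}\label{lem:key}
Suppose that $f=cq^j+\cdots$ with $c\neq0$ and $j>0$. Let $a(\lambda)\neq0$, and let $x\in\CC$ satisfy $\ee(x)=-c/a(\lambda)$.
\begin{enumerate}
\item The number $x$ is rational, and $F$ vanishes on $r^\perp$, where
$$
r=(-x,\ Q(\lambda)-j,\ -\lambda,\ 1,\ 0),\qquad Q(r)=j.
$$
\item We have $f(\tau+1/j)=f(\tau)$, and $Q(\mu-\lambda)\in j\ZZ$ for every $\mu\in\supp a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equation of $r^\perp$ is $\omega+(\lambda,z)+(Q(\lambda)-j)\tau=x$. After a Heisenberg substitution we can assume that $\lambda=0$.

Every term $q^n\zeta^\mu s^t$ of $F$ satisfies $n/j+t\geq1$, and equality holds only for $q^j$ and $s$. Put $Y=(1/j,0,1)$. As $y\to\infty$ we obtain
\begin{equation}\label{eq:limit}
e^{2\pi y}F(Z+iyY)\longrightarrow cq^j+a(0)s,
\end{equation}
locally uniformly in $Z\in\CC^l$. The limit vanishes at $Z_0=(0,0,x)$. By Hurwitz's theorem there are points $Z_y\to Z_0$ such that $Z_y+iyY$ lies on a mirror $r_y^\perp$. We take $r_y$ primitive in $M$.

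By Lemma \ref{lem:perp}, $(r_y,e_1)=0$ for large $y$. The mirror is then an affine hyperplane $\ell_y(Z)=x_y$, where the real linear form $\ell_y$ is given by the image of $r_y$ in the Lorentzian space $e_1^\perp/\QQ e_1$, and $x_y$ lies in a fixed discrete subset of $\QQ$. Taking imaginary parts gives $\ell_y(Y+\im Z_y/y)=0$. Thus the images of the $r_y$ are lattice vectors of bounded norm, orthogonal to vectors which converge to the vector $Y$ of negative norm. They therefore lie in a finite set.

Along a subsequence $\ell_y=\ell$ is constant, and then $\ell(Y)=0$. Moreover $x_y=\ell(Z_y)$ converges, so it is eventually constant. We have found a mirror whose affine hyperplane contains $Z_0$ and is invariant under translation by $\CC Y$. The limit in \eqref{eq:limit} vanishes on this hyperplane, which must therefore be $\omega-j\tau=x$. This proves (1).

The reflection in this mirror is $(\tau,z,\omega)\mapsto((\omega-x)/j,\ z,\ j\tau+x)$. We can replace $x$ by $x+1$. Composing the two reflections and using (B), we obtain
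$$
F(\tau+1/j,\ z,\ \omega-1)=F(\tau,z,\omega).
$$
The coefficients of $s^0$ and $s^1$ in this identity give (2).
\end{proof}

We now compare two cusps. Let $S=\sm0{-1}10$ and write $\phi|S=\sum a'(\mu)q^{Q(\mu)}\zeta^\mu$. If $P$ is any lattice of periods of $a$, then Poisson summation shows that $a'$ is supported on the dual lattice $P'$, where it is given by
\begin{equation}\label{eq:poisson}
a'(\mu)=\frac{i^{-k}}{\sqrt{\det P}}\sum_{\lambda\in K/P}a(\lambda)\ee(-(\lambda,\mu)).
\end{equation}
The substitution $z\mapsto z+\mu'$ preserves $\supp a$ and translates $\supp a'$. Hence we can always arrange $a(0)a'(0)\neq0$ by Heisenberg substitutions.

\begin{lemma}\label{lem:two}
Suppose that $f=cq+\cdots$ and $f|S=c'q^{1/N}+\cdots$ for a positive integer $N$, and that $cc'a(0)a'(0)\neq0$. Let $\kappa^2$ be the largest square dividing $N$, and let $P$ be the dual of the lattice spanned by $\supp a'$.
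\begin{enumerate}
\item The function $a$ is $P$-periodic, and $P$ is an even lattice of level dividing $N$.
\item For $\lambda\in\supp a$ and $\mu\in\supp a'$, the number
$$
\xi(\lambda,\mu)=\frac{c\,a'(\mu)}{c'\,a(\lambda)}\,\ee((\lambda,\mu))
$$
is a $\kappa$-th root of unity.
\item The number $i^k(c'/c)\sqrt{\det P}$ lies in $\ZZ[\ee(1/\kappa)]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Periodicity follows from Fourier inversion, and it implies $P\subset\supp a$. Thus $P$ is even by Lemma \ref{lem:key} (2). The same lemma for $F\circ S$ shows that $NQ(\mu-\mu')\in\ZZ$ for all $\mu,\mu'\in\supp a'$. As $0\in\supp a'$, the form $NQ$ is integral on $P'$. This proves (1).

Let $\ee(x)=-c/a(\lambda)$ and $\ee(x')=-c'/a'(\mu)$. We apply Lemma \ref{lem:key} (1) to $F$ and to $F\circ S$, and move the second mirror by $S$. This gives mirrors of $F$ orthogonal to
\begin{equation}\label{eq:roots}
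r=(-x,\ Q(\lambda)-1,\ -\lambda,\ 1,\ 0),\qquad r'=(Q(\mu)-1/N,\ x',\ -\mu,\ 0,\ 1).
\end{equation}
Here $Q(r)=1$, $Q(r')=1/N$ and $(r,r')=(\lambda,\mu)+x-x'$. By \eqref{eq:cartan} we have $N(r,r')^2\in\ZZ$, and so $\kappa(r,r')\in\ZZ$. Since $\xi(\lambda,\mu)=\ee((r,r'))$, we obtain (2).

Finally, \eqref{eq:poisson} with $\mu=0$ says that the number in (3) is the sum of $\xi(\lambda,0)^{-1}$ over $\lambda\in(\supp a)/P$.
\end{proof}

The last lemma concerns the cusps where $f$ does not vanish. For a primitive vector $v\in\ZZ^2$, let $C(v)$ be the constant term of $f|\gamma$, where $\gamma\in\SL_2(\ZZ)$ has first column $v$. If $f$ is modular for $\Gamma(n)$, then $C(v)$ depends only on $v$ modulo $n$. Let $\chi_D$ be the Kronecker character.

\begin{lemma}\label{lem:constant}
For sufficiently divisible $N_0$, we have $C(uv)=\chi_D(u)C(v)$ for all $u\in(\ZZ/N_0\ZZ)^\times$ and all primitive $v\in(\ZZ/N_0\ZZ)^2$.
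\end{lemma}
\begin{proof}
By (C) we can choose $N_0$ divisible by $D$ such that $\Gamma(N_0)$ fixes $F$. Replacing $F$ by a translate under $\SL_2(\ZZ)$, we can assume that $v=(1,0)$. Let $\gamma\in\SL_2(\ZZ)$ be congruent to $\mathrm{diag}(u,u^{-1})$ modulo $N_0$.

Fix $t>0$. By (A), $\phi_t(\tau,0)$ is a linear combination of theta series of cosets of a lattice in a rescaling of $K$. Without changing $F\circ\gamma$, we can choose $\gamma$ to be diagonal modulo the level of these theta series as well. Then $\gamma$ permutes the cosets, fixes the zero coset, and multiplies each theta series by $\chi_D(u)$. Hence it multiplies the constant term of $\phi_t(\tau,0)$ by $\chi_D(u)$.

It follows that the limit of $F\circ\gamma-\chi_D(u)F$ as $\im\tau\to\infty$ is the constant $C(uv)-\chi_D(u)C(v)$. This limit is a boundary value at another isotropic plane, so it is a modular form of weight $k>0$ in $\omega$. Therefore it is zero.
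\end{proof}

\section{A proof of Theorem \ref{MTH2}}\label{sec:boundary}
For a nonzero vector $v=(x,y)\in\QQ^2$, choose $\gamma\in\SL_2(\QQ)$ with first column $v$. Let $\ord(v)$ be the leading exponent of $f|\gamma$, and put
$$
T_v^t=\gamma\begin{pmatrix}1&t\\0&1\end{pmatrix}\gamma^{-1}=\begin{pmatrix}1-txy&tx^2\\-ty^2&1+txy\end{pmatrix}.
$$
Lemma \ref{lem:key} for $F\circ\gamma$ says that $T_v^{1/\ord(v)}$ fixes $f$ whenever $\ord(v)>0$.

\begin{lemma}\label{lem:group}
After a substitution in $\GL_2^+(\QQ)$, there are positive integers $m$ and $h$ such that $f$ is invariant under $\Gamma(m,h)$, and every primitive $v=(x,y)\in\ZZ^2$ satisfies
\begin{equation}\label{eq:orders}
\ord(v)=0\qquad\text{or}\qquad\ord(v)=\frac{\gcd(y,m)}{mh}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the set of all $T_v^{1/\ord(v)}$ with $\ord(v)>0$. As $f$ has positive weight and no zeros in $\HH$, it vanishes on a whole orbit of cusps. Thus $\mathcal T$ contains non-commuting elements.

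Let $G$ be the closure in $\SL_2(\Af)$ of the group generated by $\mathcal T$. The stabilizer of $f$ in $\SL_2(\QQ)$ is discrete and contains a congruence subgroup. Hence $G$ is compact, and $G\cap\SL_2(\QQ)$ fixes $f$. The closure of the group generated by a unipotent element contains its $p$-component for every $p$. Therefore $G=\prod_pG_p$, where $G_p\subset\SL_2(\QQ_p)$ is topologically generated by $\mathcal T$. For almost all $p$ we have $G_p=\SL_2(\ZZ_p)$.

Fix $p$. By compactness, $2-\tr(AB)\in\ZZ_p$ for all $A,B\in\mathcal T$. Choose a pair for which this number has the least valuation $\nu$. In a suitable basis of $\QQ_p^2$,
$$
A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\up^\nu&1\end{pmatrix},\qquad u\in\ZZ_p^\times.
$$
These matrices topologically generate the group of all $\sm abcd\in\SL_2(\ZZ_p)$ with $c\equiv0$ and $a\equiv d\equiv1$ modulo $p^\nu$. This is clear for $\nu=0$. For $\nu>0$ it follows from the triangular decomposition, because $\sm1101\sm10c1$ has diagonal part $\mathrm{diag}(1+c,(1+c)^{-1})$.

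Write any element of $\mathcal T$ as $T_{(x,y)}^t$ in this basis. Pairing it with $A$ and with $B$, we see from the minimality of $\nu$ that $ty^2\in p^\nu\ZZ_p$ and $tx^2\in\ZZ_p$. Hence $txy$ has valuation at least $\nu/2$. Let $\nu'$ be the minimum of $\nu$ and the valuations of all the numbers $txy$. The classes of the $1-txy$ generate the group of all units congruent to $1$ modulo $p^{\nu'}$ in $\ZZ/p^\nu\ZZ$. (For $p=2$ and $\nu'=1$, this uses $\nu\leq2$.) Therefore
$$
G_p=\left\{\sm abcd\in\SL_2(\ZZ_p): c\equiv0\bmod p^\nu,\quad a\equiv d\equiv1\bmod p^{\nu'}\right\},\qquad \nu/2\leq\nu'\leq\nu.
$$

Put $h=\prod_pp^{\nu-\nu'}$ and $m=\prod_pp^{2\nu'-\nu}$. Then $G$ is conjugate in $\GL_2(\Af)$ to the closure of $\Gamma(m,h)$. This closure is normalized by $\mathrm{diag}(u,1)$ for $u\in\widehat\ZZ^\times$. By strong approximation we can therefore take the conjugating element in $\GL_2^+(\QQ)$, and we assume that $G\cap\SL_2(\QQ)=\Gamma(m,h)$.

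For primitive $v=(x,y)$, the matrix $T_v^t$ lies in $\Gamma(m,h)$ if and only if $t\in w\ZZ$, where $w=mh/\gcd(y,m)$. Suppose that $\ord(v)>0$. Then $1/\ord(v)\in w\ZZ$ by the definition of $G$, and $w\ord(v)\in\ZZ$ because $T_v^w$ fixes $f$. Thus $\ord(v)=1/w$.
\end{proof}

Let $\alpha(m)$ be the average of $\gcd(y,m)/m$ over the primitive vectors $(x,y)$ modulo $m$. The function $\alpha$ is multiplicative, and
$$
\alpha(p^e)=\frac{2p+(e-1)(p-1)}{p^e(p+1)},\qquad e\geq1.
$$
The product of the $f|\gamma$ over $\gamma\in\Gamma(m,h)\backslash\SL_2(\ZZ)$ is a form of level one without zeros in $\HH$. By the valence formula, the average of $\ord(v)$ over primitive vectors is $k/12$. We conclude from \eqref{eq:orders} that
\begin{equation}\label{eq:valence}
\frac k{12}\leq\frac{\alpha(m)}h\leq\alpha(mh),
\end{equation}
and that the first inequality is an equality if and only if $f$ is a cusp form.

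\begin{proof}[Proof of Theorem \ref{MTH2}]
We discuss the two cases separately.

(1) Suppose that $f$ is a cusp form. For $d\mid m$, let $\beta_d$ be the product over all $p^e\,\|\,m$ of the following factors: $p/(p^e(p+1))$ if the exponent of $p$ in $d$ is $0$ or $e$, and $(p-1)/(p^e(p+1))$ otherwise. Summing geometric series at each prime, we find
$$
\sum_{d\mid m}\beta_d=\alpha(m),\qquad\sum_{d\mid m}\beta_d\frac{\gcd(y,d)^2}d=\frac{\gcd(y,m)}m.
$$
The order of $\eta(d\tau)^{24}$ at $(x,y)$ is $\gcd(y,d)^2/d$. Hence a power of the quotient of $f$ by $\prod_d\eta(d\tau)^{24\beta_d/h}$ is a modular function without zeros or poles. Up to a constant factor,
\begin{equation}\label{eq:eta}
f(h\tau)=\prod_{d\mid m}\eta(hd\tau)^{24\beta_d/h}.
\end{equation}

We show that the exponents are integers, by an argument familiar from the theory of modular units \cite{KL81}. The series \eqref{eq:eta} is a congruence modular form with rational coefficients, so it has bounded denominators. Some power of it has integral coefficients. By Gauss's lemma the series itself has integral coefficients. The exponents in its product expansion are then integers, and so are the numbers $24\beta_d/h$.

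The $\beta_d$ generate the group $\delta(m)^{-1}\ZZ$, where $\delta$ is multiplicative, $\delta(p)=p+1$, and $\delta(p^e)=p^e(p+1)$ for $e\geq2$. Thus $h\delta(m)$ divides $24$. As $k=12\alpha(m)/h$ is an integer, we obtain the following possibilities.
\[
\small
\renewcommand\arraystretch{1.3}
\begin{array}{|c|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline
m&1&2&3&4&5&6&7&8&11&14&15&23\\ \hline
kh&12&8&6&5&4&4&3&3&2&2&2&1\\ \hline
h&1,2,3,4,6,12&1,2,4,8&1,2,3,6&1&1,2,4&1,2&1,3&1&1,2&1&1&1\\ \hline
\end{array}
\]
By \eqref{eq:eta}, they give the $28$ shapes in the order listed in the theorem.

(2) Suppose that $f$ is not a cusp form, and put $n=mh$. By \eqref{eq:orders} the zeros of $f$ are simple, in the sense that each nonzero order is the reciprocal of the width $w$. The function $C$ is nonzero and depends only on $v$ modulo $n$. By Lemma \ref{lem:constant}, $\chi_D$ is trivial on units congruent to $1$ modulo $n$, so $D\mid n$. Note that $D$ has sign $(-1)^k$.

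If $k\geq5$, then \eqref{eq:valence} leaves $(m,h)=(1,1)$, $(2,1)$, $(3,1)$, $(1,2)$. These groups have $1$, $2$, $2$, $3$ cusps, and a vanishing cusp contributes $1$, $1/3$, $1/4$, $1/6$ respectively to the average of $\ord$. At least one cusp contributes nothing, so the average is at most $1/3$, a contradiction.

For $k\leq4$, the conditions $\alpha(n)>k/12$ and $D\mid n$ give
\begin{equation}\label{eq:list}
\renewcommand\arraystretch{1.3}
\begin{array}{|c|l|l|}
\hline
k&n&D\\ \hline
4&n\leq4&1\\
3&n\leq6&-3,\ -4\\
2&n\leq10\text{ or }n=12&1,\ 5,\ 8,\ 12\\
1&n\leq22\text{ or }n=24,25,26,27,28,30,36&-3,-4,-7,-8,-11,-15,-19,-20,-24\\ \hline
\end{array}
\end{equation}
The values $n=13$, $17$, $26$ do not occur, since they are not divisible by a negative fundamental discriminant.

It remains to exclude $n=19$, which also excludes $D=-19$. In this case \eqref{eq:valence} forces $(m,h)=(19,1)$. By Lemma \ref{lem:constant}, the zero set of $C$ is invariant under scalars as well as under $\Gamma(19,1)$. Together these have two orbits on primitive vectors modulo $19$, and $f$ vanishes on exactly one of them. Either orbit contributes $1/20$ to the average of $\ord$, whereas the average is $1/12$. This contradiction completes the proof.
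\end{proof}

\section{A proof of Theorem \ref{MTH1}}\label{sec:spaces}
We first recall some facts on quadratic forms. There are at most two spaces over $\QQ_p$ of dimension $2k$ and discriminant $D$. If $D$ is not a square in $\QQ_p$, they are similar and $p\notin\Sigma$. If $D$ is a square, one is hyperbolic and the other, if it exists, has an anisotropic kernel of dimension $4$. By the Hasse principle for similarity \cite{Ono55}, the triple $(l,D,\Sigma)$ therefore determines the similarity class of $K$. We have $p\notin\Sigma$ if $K\otimes\QQ_p$ contains an even unimodular lattice. Finally, Hilbert reciprocity gives
\begin{equation}\label{eq:parity}
|\Sigma|\equiv k/2\bmod 2\qquad\text{if }D=1.
\end{equation}

\begin{lemma}\label{lem:N}
We can choose coordinates in which Lemma \ref{lem:two} applies, with $N=mh^2$ if $f$ is a cusp form and with $N\mid(mh)^4$ in general. In particular, every prime in $\Sigma$ divides $mh$.
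\end{lemma}
\begin{proof}
Let $v$ and $v'$ be independent vectors of positive order. We move the corresponding cusps to $\infty$ and $0$, and rescale $\tau$ so that the order at $\infty$ is $1$. The order at $0$ becomes $1/N$, where
$$
N=\frac{\det(v,v')^2}{\ord(v)\ord(v')}.
$$
If $f$ is a cusp form, we take $v=(1,0)$ and $v'=(0,1)$. The new boundary value is \eqref{eq:eta}, and $N=mh^2$. In general we take a primitive $v$ of order $1/w>0$, complete it to a basis $v,v''$ of $\ZZ^2$, and put $v'=v+mhv''$. Then $\ord(v')=1/w$ and $N=(mhw)^2$, where $w\mid mh$. The last claim holds because the lattice $P$ is unimodular at all primes not dividing $N$.
\end{proof}

\begin{lemma}\label{lem:disc}
Suppose that $f$ is a cusp form. If $k$ is even, then $D=1$. If $k$ is odd, then $D$ is the discriminant of $\QQ(\sqrt{-m})$, except possibly for the shapes $8^116^1$ and $12^2$. For these two shapes $D\in\{-3,-4,-8\}$.
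\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:two} to the form \eqref{eq:eta}. Since $\beta_d=\beta_{m/d}$, the transformation law of $\eta$ gives $c'/c=i^{-k}N^{-k/2}$. Hence
\begin{equation}\label{eq:det}
\sqrt{\det P/N^k}\in\ZZ[\ee(1/\kappa)].
\end{equation}
Apart from the two exceptional shapes we have $\kappa\in\{1,2,3,4,6\}$. The real number \eqref{eq:det} is then an integer, so $\det K$ equals $m^k$ up to squares. For the exceptional shapes $k=1$ and $(N,\kappa)=(128,8)$ or $(144,12)$. The number \eqref{eq:det} lies in $\QQ(\sqrt2)$ or $\QQ(\sqrt3)$ respectively, so $\det K$ is $1$, $2$ or $3$ up to squares.
\end{proof}

One shape needs a third cusp.

\begin{lemma}\label{lem:six}
If $f$ has shape $1^22^23^26^2$, then $\Sigma$ is empty.
\end{lemma}
\begin{proof}
Here $k=4$, $N=6$ and $\kappa=1$, so $\xi(\lambda,\mu)=1$ in Lemma \ref{lem:two}. It follows that $a$ and $a'$ are constant on their supports, and that these supports pair integrally. Hence $\supp a=P$, and \eqref{eq:poisson} gives $\det P=6^4$. As $P$ has squarefree level,
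$$
P\otimes\ZZ_3=P_0\oplus P_1(3),
$$
where $P_0$ and $P_1$ are unimodular of rank $4$ and have the same determinant up to squares. Put $\varepsilon=1$ if they are hyperbolic and $\varepsilon=-1$ otherwise. The Gauss sum $\sum_{\lambda\in P/3P}\ee(Q(\lambda)/3)$ is a positive multiple of $\varepsilon$.

We now substitute $\tau\mapsto\tau+1/3$ and mark the new data by a tilde. We have $\tilde c=c\,\ee(1/3)$ and $\tilde a(0)=a(0)$. By \eqref{eq:poisson} for the lattice $3P$, the number $\tilde a'(0)$ is a positive multiple of $\varepsilon a(0)$.

The form $f=c(q-2q^2+\cdots)$ is a newform of weight $4$ and level $6$. Its second coefficient shows that it is fixed by the Atkin--Lehner involution $W=\sm2164$. The matrix $W^{-1}\sm1{1/3}01S$ acts by $\tau\mapsto\tau/18-2/3$. Thus $\tilde f|S$ is a positive multiple of $f(\tau/18-2/3)$, and $\tilde c'$ is a positive multiple of $c\,\ee(1/3)$.

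Lemma \ref{lem:two} applies again, now with $N=18$. It shows that $\tilde\xi(0,0)$, which is a positive multiple of $\varepsilon$, is a cube root of unity. Therefore $\varepsilon=1$ and $3\notin\Sigma$. By \eqref{eq:parity} we also have $2\notin\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1}]
We first prove that (1) implies (3). Recall that every prime in $\Sigma$ divides $mh$, and that $D$ is a square at such a prime. We use \eqref{eq:parity} and Lemma \ref{lem:disc} for the cuspidal shapes, and \eqref{eq:list} otherwise.
\begin{itemize}
\item $k=12$, $8$, $6$ or $5$. Then $f$ is a cusp form, and $mh$ is $1$, $2$, $3$ or $4$. For $k=12$ and $8$ we get $D=1$ and $\Sigma=\emptyset$. For $k=6$ we get $D=1$ and $\Sigma=\{2\}$ or $\{3\}$. For $k=5$ we get $D=-4$ and $\Sigma=\emptyset$. No other $k\geq5$ occurs.
\item $k=4$. Then $D=1$ and $|\Sigma|$ is even. Either $mh$ is a prime power or Lemma \ref{lem:six} applies. In both cases $\Sigma=\emptyset$.
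\item $k=3$. Then $D\in\{-3,-4,-7,-8\}$. Every prime factor of $mh$ divides $D$, except possibly the inert prime $2$ when $D=-3$. Thus $\Sigma=\emptyset$.
\item $k=2$. If $D=1$, then $|\Sigma|$ is odd. Since $mh$ has at most two prime factors, all at most $11$, we get $\Sigma=\{p\}$ with $p\leq11$. Otherwise $(D,mh)$ is $(5,5)$, $(5,10)$, $(8,8)$ or $(12,12)$, and $\Sigma=\emptyset$.
\item $k=1$. Then $\Sigma=\emptyset$. The cuspidal shapes give $D\in\{-3,-4,-7,-8,-11,-20,-23\}$. The only further values in \eqref{eq:list} are $-15$ and $-24$, because $-19$ has been excluded.
\end{itemize}
These are the $27$ triples of Table \ref{tab}.

We next prove that (3) implies (2). Each shape $\prod d^{b_d}$ in Table \ref{tab} belongs to an element $g\in\Co$ by \cite[Table I]{Kon85}, that is, $g$ has characteristic polynomial $\prod(X^d-1)^{b_d}$. The lattice $\Lambda^g$ has rank $\sum b_d$. Its orthogonal complement has the same determinant as $\Lambda^g$, and $1-g$ has determinant $\prod d^{b_d}$ on this complement. As $\Co$ is perfect, $g$ has trivial spinor norm. Zassenhaus' formula \cite{Zas62} then shows that $\det\Lambda^g$ equals $\prod d^{b_d}$ up to squares. This gives the stated values of $l$ and $D$.

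The space $(2U\oplus\Lambda^g)\otimes\QQ$ carries $\Phi_g$, so it is in the table by the first part of the proof. This determines $\Sigma$ unless $D=1$ and $l=6$ or $14$. If $g$ has order a power of $p$, then $\Lambda^g$ is unimodular away from $p$, and $\Sigma=\{p\}$ by \eqref{eq:parity}. The remaining shapes $6^4$, $1^13^15^115^1$ and $1^12^17^114^1$ belong to coordinate permutations in $M_{24}$. Their fixed spaces are similar to the norm forms of the quaternion algebras $(-1,-1)$, $(-3,-5)$ and $(-2,-7)$. The finite ramified primes of these algebras are $2$, $5$ and $7$, respectively.

Finally, (2) implies (1) by the theorem of \cite{WW22} quoted in the introduction.
\end{proof}

\section{A proof of Theorem \ref{MTH3}}\label{sec:primes}

\begin{lemma}\label{lem:good}
Every prime $p\nmid mh$ is good for $F$.
\end{lemma}
\begin{proof}
We use the coordinates of Lemma \ref{lem:N}. Then $p\nmid N$, and $M_p=(2U\oplus P)\otimes\ZZ_p$ is even and unimodular. Let $H$ be the closure of the stabilizer of $F$ in $\Spin(V)(\Af)$. Unipotent elements lift canonically to the spin group, and $H$ contains the $p$-component of every rational unipotent element which fixes $F$.

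For $\lambda\in P$, consider the mirrors $r^\perp$ of \eqref{eq:roots} with parameters $x$ and $x+1$. The product of the two reflections fixes $F$. It is the translation of the tube domain by $\pm u_\lambda$, where
$$
u_\lambda=(Q(\lambda)-1,\ -\lambda,\ 1)\in U\oplus P.
$$
We have $u_{\lambda+\mu}-u_\lambda-u_\mu+u_0=((\lambda,\mu),0,0)$. Since $P\otimes\ZZ_p$ is unimodular, the $u_\lambda$ span $(U\oplus P)\otimes\ZZ_p$. Hence $H$ contains the unipotent radical of the stabilizer of $e_1$ in $\Spin(M_p)$.

Now take $\lambda=\mu=0$ in \eqref{eq:roots}. After translating $\omega$ we can assume that $x=0$, and then $\kappa x'\in\ZZ$. Thus $r'\in M_p$, and $Q(r')=1/N$ is a unit. The reflection $\sigma_{r'}$ preserves $M_p$ and normalizes $H$. It sends $e_1$ to $e_1+Nr'$, whose inner product with $e_1$ is the unit $-N$. So $H$ also contains the opposite unipotent radical.

Commutators of these two groups give all the remaining root subgroups of $\Spin(M_p)$. The root subgroups generate $\Spin(M_p)$, because it is the group of $\ZZ_p$-points of a simply connected quasi-split group. The lemma follows.
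\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH3}]
By Section \ref{sec:boundary}, every prime factor of $mh$ is one of $2$, $3$, $5$, $7$, $11$, $23$. All other primes are good by Lemma \ref{lem:good}. Conversely, each of these six primes divides the discriminant $D$ of a space with $l=4$ in Table \ref{tab}. No rescaling of that space contains an even unimodular lattice at this prime, so the prime is bad for the corresponding product $\Phi_g$.
\end{proof}

\end{document}
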